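\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,paralist}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\set}[1]{{\left\{#1\right\}}}
\newcommand{\abs}[1]{{\left\vert#1\right\vert}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
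\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Eig}{Eig}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lap}{Lap}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[Universality of graph hypersurfaces]{Local universality of graph hypersurfaces\\ and the monodromy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14B05; Secondary 05C31, 14E15, 14E18, 32S40, 81Q30}
\keywords{Configuration, Feynman, Kirchhoff, Symanzik, singularity, universality, monodromy, resolution}

\begin{abstract}
Given a polynomial $f$ with algebraic coefficients, we construct a primitive $\phi^4$ graph whose singularities encode those of $f$.
Near a suitable point, its Kirchhoff polynomial is the determinant of a symmetric $6\times6$ matrix that is generic except for one condition: a trace equals $f$ plus a nondegenerate quadratic form.
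Its second Symanzik polynomial has a singularity stably equivalent to $f$ itself.

It follows that the local topological monodromy conjecture is equivalent to its special case for graph hypersurfaces.
In characteristic other than $3$, a functorial log resolution of graph hypersurfaces would give a log resolution of every such $f$.
For configuration hypersurfaces, we show that universality sets in exactly at multiplicity three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Graph hypersurfaces}

The Feynman integral of a connected graph $G=(V,E)$ with massless edges is built from two polynomials in the edge variables.
In Kirchhoff form they are
\[
\psi_G=\sum_{T}x^T,\qquad
\psi_G(p)=\sum_{T_1\sqcup T_2}\langle p_{T_1},p_{T_1}\rangle\, x^{T_1\sqcup T_2}.
\]
The sums run over spanning trees and spanning $2$-forests, and $x^T=\prod_{e\in T}x_e$.
The \emph{momenta} $p_v$, $v\in V$, lie in a vector space with a symmetric bilinear form and add up to zero, and $p_{T_1}$ is their sum over the vertices of $T_1$.
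Inverting the variables and clearing denominators gives the two \emph{Symanzik polynomials}.
On the torus $\TT^E$, where all $x_e\ne0$, the two versions have the same singularities.

Belkale and Brosnan \cite{BB03} showed that the \emph{graph hypersurfaces} $X_G=\set{\psi_G=0}$ generate a localization of the Grothendieck ring of varieties.
Their local geometry has so far appeared to be much better behaved.
Bloch, Esnault and Kreimer \cite{BEK06} viewed $\psi_G$ as a \emph{configuration polynomial} $\psi_W=\det Q_W$, where $Q_W$ is the restriction of the generic diagonal quadratic form to a subspace $W\subseteq\KK^E$.
Patterson \cite{Pat10} identified the multiplicity of $\psi_W$ with the corank of $Q_W$.
Denham, Schulze and Walther \cite{DSW21} proved that the first two degeneracy schemes of $Q_W$ are reduced, and related their dimension and irreducibility to matroid connectivity.
They proposed to look for further uniform properties, and named the log canonical threshold and embedded resolution among the next goals.

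Part of this program has succeeded.
Irreducible configuration hypersurfaces have rational singularities (see \cite{BW24,BMW24}), so the log canonical threshold is $1$.
They also have explicit resolutions by tropical compactifications, although not embedded ones (see \cite{BDSW26}).
For complete graphs, $\psi_G$ is the generic symmetric determinant, whose embedded resolution, zeta function and $b$-function are all known (see \cite{LZ26}).
We show that for general graphs these finer questions contain their counterparts for arbitrary hypersurfaces.

\subsection{Universality}

Mn\"ev \cite{Mne88} used von Staudt's ruler constructions to encode arbitrary equations by incidences of points and lines.
Vakil \cite{Vak06} deduced that many moduli spaces have all singularities, and Panina \cite{Pan20} obtained a version for equilibrium stresses.
The proof of Belkale and Brosnan also rests on Mn\"ev's theorem.
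We borrow from it the passage from graphs to symmetric matrices with prescribed zeros.
Their conclusion, however, is reached by cutting varieties into pieces and does not describe any germ of $X_G$.

Since $X_G$ has rational singularities when it is irreducible, not every germ occurs on it.
Our aim is a normal form for $\psi_G$ itself that contains an arbitrary polynomial, and from which the invariants of that polynomial can be recovered.

\subsection{Summary of results}

Two hypersurface germs are \emph{equivalent} if they are connected by smooth pullbacks (see Definition~\ref{germ}).
For a germ $f$, write
\[
f^{[N]}:=f+y_1z_1+\dots+y_Nz_N
\]
with new variables $y_i,z_i$.
For a germ $g$, let $D_6(g)$ be the germ of
\[
\det\begin{pmatrix}A&Y\\Y^t&B\end{pmatrix}\quad\text{on the smooth variety}\quad\set{\tr Y=g}
\]
at $A=B=Y=0$, where $A,B,Y$ are $3\times3$ matrices and $A,B$ are symmetric.
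A \emph{primitive $\phi^4$ graph} is a logarithmically divergent graph of $\phi^4$ theory without subdivergences (see Definition~\ref{prim}).

\begin{mainthm}
Let $f\in\ZZ[u_1,\dots,u_m]$.
For every sufficiently large $N$, there is a primitive $\phi^4$ graph $G$ with the following properties.
Let $\KK$ be any algebraically closed field, and consider $f$ as a germ at any of its zeros in $\KK^m$.
\begin{enumerate}[(a)]
\item At some point of $\TT^E$, the germ of $\psi_G$ is equivalent to $D_6(f^{[N]})$.
\item If $\ch\KK\ne2$, then there are momenta $p$, supported on seven vertices, such that the germ of $\psi_G(p)$ at some point of $\TT^E\setminus X_G$ is equivalent to $f^{[N+8]}$.
\end{enumerate}
The same holds for the two Symanzik polynomials.
\end{mainthm}

Polynomials with algebraic coefficients are covered as well (see Remark~\ref{alg}).
We draw two consequences.

The first concerns the monodromy conjecture, which goes back to Igusa (see \cite{Vey24}).
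We use the form given by Denef and Loeser \cite{DL92} for the local topological zeta function.
\emph{This conjecture holds for all complex polynomials if and only if it holds for the Kirchhoff polynomials of primitive $\phi^4$ graphs at points of multiplicity six.}
Its strong form is equivalent to its special case for the polynomials $\psi_G(p)$ (see Theorem~\ref{mc}).

The second concerns positive characteristic.
\emph{Unless $\ch\KK=3$, a log resolution of graph hypersurfaces that commutes with smooth morphisms yields a log resolution of every polynomial with algebraic coefficients} (see Theorem~\ref{res}).

For complex configurations, we locate the threshold exactly.
Up to multiplicity two, which is the range of the degeneracy schemes in \cite{DSW21}, all monodromy eigenvalues are $\pm1$ (see Proposition~\ref{two}).
At multiplicity three, the analogue of part (a) already holds (see Theorem~\ref{three}).

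We do not know whether multiplicity six is optimal for graphs, or whether $G$ can be chosen planar.
The points we construct are not claimed to lie in the domain of integration.

\subsection{Outline of the proof}

A ruler construction that evaluates $f$ gives vectors $a_i,b_j\in\KK^3$, for its points and lines, and a set $I$ of incidences.
One distinguished incidence expresses that the result is zero (see Lemma~\ref{staudt}).
We attach a Lagrange multiplier $x_{i,j}$ to each incidence, as in the Cayley trick and the Landau equations.
The function
\[
\sum_{(i,j)\in I}x_{i,j}\,a_i^tb_j=\tr(a^tXb)
\]
is then stably equivalent to $f$ (see Lemma~\ref{lagrange}).

Next we place $X$ as the off-diagonal block of a symmetric matrix with generic diagonal blocks.
The key observation is that, in suitable coordinates, this matrix has a $6\times6$ Schur complement whose off-diagonal block is \emph{exactly} $a^tXb$ (see Lemma~\ref{schur}).
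The multipliers of eight incidences forming a quadrilateral make the traceless part of this block generic.
This gives the normal form (see Proposition~\ref{first}).

The symmetric matrix is the Laplacian of a union of cliques.
We replace each clique by a $4$-valent electrical network that can imitate it, and which has enough edge connectivity to exclude subdivergences (see \S\ref{graphs}).

For the monodromy conjecture, we compute the zeta function and the monodromy eigenvalues of $D_6(g)$ from those of $g$ (see Lemmas~\ref{zeta} and \ref{eig}).
For resolution, we recover $f$ by restricting $D_6(f^{[N]})$ to the fixed locus of a group action.

\section{Germs and incidence structures}

In this section, we express an arbitrary germ by incidences in the projective plane.
The field $\KK$ is algebraically closed throughout.

\subsection{Germ basics}

\begin{dfn}[Equivalence of germs]\label{germ}
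A \emph{germ} is a regular function $g$ on a smooth variety $\cV$, considered near a base point at which it vanishes.
We write $\approx$ for the equivalence relation generated by multiplication with units and by pullback along pointed morphisms that are smooth at the base point.
\end{dfn}

\begin{dfn}[Determinantal models]\label{model}
Denote by $\Sym_k$ the space of symmetric $k\times k$ matrices.
For $k=3$ and $k=6$, respectively, define a linear form $\lambda$ on it by
\[
\lambda(S):=\tr S,\qquad \lambda\begin{pmatrix}A&Y\\Y^t&B\end{pmatrix}:=\tr Y.
\]
For a germ $g$ at $v^0\in\cV$, the variety
\[
\cV_k(g):=\set{(S,v)\in\Sym_k\times\cV\mid\lambda(S)=g(v)}\cong\ker\lambda\times\cV
\]
is smooth.
We denote by $D_k(g)$ the function $\det S$ on it, with base point $(0,v^0)$.
It has multiplicity $k$ there.
\end{dfn}

If $g\approx g'$, then $g^{[N]}\approx g'^{[N]}$ and $D_k(g)\approx D_k(g')$.
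Indeed, both constructions commute with pullback, and a unit is absorbed by rescaling $z$ or $S$.

\begin{lem}[Transversality]\label{trans}
For $0\ne S\in\Sym_6$, the function $h\mapsto\lambda(hSh^t)$ on $\GL_6$ has nonzero differential at the identity.
\end{lem}

\begin{proof}
Its derivative in the direction $\left(\begin{smallmatrix}p&q\\r&s\end{smallmatrix}\right)$ is $\tr(pY+qB+Ar^t+Ys^t)$.
\end{proof}

\begin{rmk}[Algebraic coefficients]\label{alg}
Suppose that the coefficients of $f$ are algebraic over the prime field.
Up to a constant factor, $f(u)=F(\theta,u)$ where $F\in\ZZ[v,u]$ and $\theta\in\KK$ is a simple zero of some $h\in\ZZ[v]$.
Near $v=\theta$, we have $F=f+hr$ with $r$ regular.
The integer polynomial
\[
F(v,u)+w\,h(v)=f+h\cdot(w+r)
\]
therefore has a germ equivalent to $f^{[1]}$, for each zero of $f$.
\end{rmk}

\subsection{Lagrange functions}

Fix a polynomial $f$ with a zero $u^0\in\KK^m$.

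\begin{lem}[Lagrange functions]\label{lagrange}
Let $c_0,\dots,c_{n}$ be germs at $v^0\in\cV$, and let $N\le n$.
Suppose that $c_1,\dots,c_N$ have independent differentials, and that $c_{N+1},\dots,c_n$ vanish on their zero scheme $R$.
Suppose further that $c_0\vert_R$ is a unit times $f(u)$, for a smooth morphism $u\colon(R,v^0)\to(\KK^m,u^0)$.
Then, near a suitable point $(x^0,v^0)$,
\[
L:=\sum_{i=0}^nx_ic_i=\eta f(u)+\sum_{i=1}^Ny_iz_i\approx f^{[N]},
\]
where $(\eta,u,y,z)$ is a smooth morphism, $\eta$ is a unit, and $y,z$ vanish at the base point.
The values $x^0_j$ for $j>N$ can be prescribed freely.
If $dc_j(v^0)=0$ for all $j>N$, then $x^0_0,\dots,x^0_N$ do not depend on them.
\end{lem}

\begin{proof}
Extend $u$ and the unit, say $\upsilon$, from $R$ to $\cV$.
Write $c_0=\upsilon f(u)+\sum_{i=1}^Nr_{0,i}c_i$ and $c_j=\sum_{i=1}^Nr_{j,i}c_i$ for $j>N$.
Set
\[
\eta:=x_0\upsilon,\quad y_i:=c_i,\quad z_i:=x_i+x_0r_{0,i}+\sum_{j>N}x_jr_{j,i}.
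\]
Take $x^0_0:=1$ and determine $x^0_1,\dots,x^0_N$ from $z=0$.
The differentials of $u,y$ are independent on $\cV$, and those of $\eta,z$ are independent in the directions of $x_0,\dots,x_N$.
Finally, $dc_j(v^0)=0$ implies $r_{j,i}(v^0)=0$.
\end{proof}

\subsection{Ruler constructions}

An \emph{incidence structure} consists of finite sets $\cP$ of points and $\cL$ of lines, and a subset $I\subseteq\cP\times\cL$.
A line is \emph{private} if it is incident to exactly one point.
For column vectors $a_i,b_j\in\KK^3$, where $i\in\cP$ and $j\in\cL$, we set
\[
c_{(i,j)}:=a_i^tb_j.
\]
We denote by $a$ and $b$ the matrices with rows $a_i^t$ and $b_j^t$.

The following is the classical construction of von Staudt, arranged so that no step degenerates for special values.

\begin{lem}[Ruler constructions]\label{staudt}
Let $f\in\ZZ[u_1,\dots,u_m]$.
For all large $N$, there is an incidence structure with
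\[
I=I_0\sqcup I_1\sqcup\set{\epsilon},\quad\abs{I_0}=8,\quad\abs{I_1}=N,
\]
such that:
\begin{enumerate}[(a)]
\item\label{sa} There are at least five points, each point lies on at least four private lines, and each line contains at most three points.
\end{enumerate}
For every $\KK$ and every zero $u^0\in\KK^m$ of $f$, there are matrices $a^0,b^0$ of rank $3$ at which all $c_\iota$, $\iota\in I$, vanish, and near which the following holds:
\begin{enumerate}[(a)]\setcounter{enumi}{1}
\item\label{sb} The matrices $a_ib_j^t$, $(i,j)\in I_0$, are linearly independent.
\item\label{sc} The $c_\iota$, $\iota\in I_0\sqcup I_1$, have independent differentials.
On their zero scheme $R$, the function $c_\epsilon$ is a unit times $f(u)$, for a smooth pointed morphism $u\colon R\to(\KK^m,u^0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $(s,t)$ for $(s:t:1)\in\PP^2$, and represent a number $t$ by the point $[t]:=(t,t)$.
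Start with the points
\[
P:=(1:0:0),\quad Q:=(0:1:0),\quad O:=[0],\quad U:=[1]
\]
and the lines $PQ$, $QO$, $OU$, $UP$.
Their incidences form $I_0$.
A matrix $h$ with $b_j^tha_i=0$ for all $(i,j)\in I_0$ has the four points as eigenvectors, and is therefore scalar.
This proves \eqref{sb}.

The expression $P_1P_2\wedge P_3P_4$ means that we add a \emph{new} line through $P_1,P_2$, a new line through $P_3,P_4$, and a new point on both.
We use the operations
\begin{align*}
(s,t)&=[s]Q\wedge[t]P, & [t]&=(s,t)P\wedge OU,\\
(1:r:0)&=O(1,r)\wedge PQ, & (1:-1:0)&=(1,0)(0,1)\wedge PQ,\\
(s,rs+t)&=(0,t)(1:r:0)\wedge[s]Q.
\end{align*}
For all $r,s,t\in\KK$, they join distinct points and intersect distinct lines.
They produce $[rs+t]$ and $[t-s]$ from $[r],[s],[t]$.

For each variable $u_i$, add a new line through $O,U$ and a new point $[u_i]$ on it.
Then construct $[f(u)]$ as a new point.
Add a new line through $O,P$, and let $\epsilon$ be its incidence with $[f(u)]$.
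Finally, add at least four private lines through each point.
Let $I_1$ consist of all incidences outside $I_0\sqcup\set{\epsilon}$.
Each additional private line increases $\abs{I_1}$ by one, so all large $N$ occur, and \eqref{sa} holds.
Running the construction at $u^0$ gives $(a^0,b^0)$.

Apart from $\epsilon$, each new vector is subject to at most two linear conditions from earlier vectors, and these conditions are independent.
So the differentials in \eqref{sc} are independent.
A point of $R$ near $(a^0,b^0)$ amounts to a projective transformation placing the first four points, a value of $u$, a member of a pencil for each private line, and a scale for each vector.
Hence $u$ is smooth.
The pairing of $[f(u)]$ with the line $OP$ is a unit times $f(u)$.
\end{proof}

\section{Symmetric matrices with prescribed zeros}

In this section, we establish the two normal forms on a linear space of matrices.
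Fix the data of Lemma~\ref{staudt}.
Let $\cM$ be the space of symmetric matrices
\[
M=\begin{pmatrix}A&X\\X^t&B\end{pmatrix}
\]
indexed by $\cP\sqcup\cL$, where $A$ and $B$ are unrestricted and $X=(x_{i,j})$ is supported on $I$.
Choose triples $\cP_0\subseteq\cP$ and $\cL_0\subseteq\cL$ that index independent rows of $a^0$ and $b^0$.
Denote the corresponding $3\times3$ blocks of $a$ and $b$ by $\bar a$ and $\bar b$.

\subsection{Schur complements}

Let $\cN$ be the variety of tuples $(A',B',a,b,X)$ where $A',B'\in\Sym_3$, the blocks $\bar a,\bar b$ are invertible, and $X$ is supported on $I$.
On it, consider
\[
Y:=a^tXb=\sum_{(i,j)\in I}x_{i,j}\,a_ib_j^t,\qquad S:=\begin{pmatrix}A'&Y\\Y^t&B'\end{pmatrix}.
\]

\begin{lem}[Reduction to size six]\label{schur}
There is a variety $\cV$ with a smooth morphism to $\cM$ and a smooth surjection onto $\cN$, on which $\det M$ is a unit times $\det S$.
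Where $S$ is invertible, the $\cP_0\times\cL_0$ block of $M^{-1}$ equals $\bar a\,(S^{-1})_{1,2}\,\bar b^t$, the index denoting the upper right block.
\end{lem}

\begin{proof}
Let the columns of $e$ and $e'$ be the unit vectors indexed by $\cP\setminus\cP_0$ and $\cL\setminus\cL_0$.
Let $\cV$ consist of the tuples $(A_1,A_2,B_1,B_2,a,\tilde b,X)$ with $A_1,B_1\in\Sym_3$ and $A_2,B_2$ symmetric, such that
\[
h:=(a\mid e),\quad h':=(\tilde b\mid e'),\quad A_2,\quad B_2,\quad
\Xi:=\begin{pmatrix}A_2&e^tXe'\\e'^tX^te&B_2\end{pmatrix}
\]
are invertible.
Define $\cV\to\cM$ by
\[
h^tAh=\diag(A_1,A_2),\qquad h'^tBh'=\diag(B_1,B_2).
\]
Variations of $A_1,A_2$ give arbitrary diagonal blocks of $h^t\,\delta A\,h$.
The variation $\delta a=e\xi$ gives the off-diagonal block $-A_2\xi$, which is also arbitrary.
The same applies to $B$, so the morphism is smooth.

Write $\Xi^{-1}=\left(\begin{smallmatrix}\alpha&\gamma^t\\\gamma&\beta\end{smallmatrix}\right)$.
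In the matrix $\diag(h,h')^t\,M\diag(h,h')$, the Schur complement of $\Xi$ has the blocks
\begin{align*}
A'&:=A_1-a^tXe'\beta e'^tX^ta,\\
B'&:=B_1-\tilde b^tX^te\alpha e^tX\tilde b,\\
Y&=a^tX\tilde b-a^tXe'\gamma e^tX\tilde b=a^tXb,\qquad b:=(1-e'\gamma e^tX)\tilde b.
\end{align*}
So $\det M$ is a unit times $\det S$.
The matrix $1-e'\gamma e^tX$ depends only on $A_2,B_2,X$, and
\[
\det(1-e'\gamma e^tX)=\det(1-\gamma e^tXe')=\det(\beta B_2)=\frac{\det A_2\det B_2}{\det\Xi}\ne0.
\]
Moreover, $b$ and $\tilde b$ have the same rows in $\cL_0$.
We may therefore replace the coordinates $A_1,B_1,\tilde b$ by $A',B',b$.
This identifies $\cV$ with the open subset of $\cN\times\set{(A_2,B_2)}$ where $A_2$, $B_2$ and $\Xi$ are invertible.
It surjects onto $\cN$.

Finally, $S^{-1}$ is a principal block of the inverse of the transformed matrix.
The rows of $h$ and $h'$ in $\cP_0$ and $\cL_0$ are $(\bar a\mid0)$ and $(\bar b\mid0)$.
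This gives the formula for $M^{-1}$.
\end{proof}

\subsection{Normal forms}

\begin{prp}[Normal form of the determinant]\label{first}
At some point of $\cM$, the germ of $\det M$ is equivalent to $D_6(f^{[N]})$.
\end{prp}

\begin{proof}
By Lemma~\ref{schur}, it suffices to consider $\det S$ at a point $(0,0,a^0,b^0,X^0)$ of $\cN$.
Let $\cN_0\subseteq\cN$ be defined by $c_\iota=0$ for $\iota\in I_0$.
The group $\GL_3$ acts on $\cN$ by $a_i\mapsto ha_i$ and $A'\mapsto hA'h^t$, which multiplies $\det S$ by $(\det h)^2$.
By Lemma~\ref{staudt}.\eqref{sb}, the orbit of the base point is transversal to $\cN_0$.
So $\GL_3\times\cN_0\to\cN$ is smooth there, and $\det S$ is equivalent to its restriction to $\cN_0$.

On $\cN_0$, the eight matrices $a_ib_j^t$ with $(i,j)\in I_0$ form a basis of the traceless matrices, and
\[
\tr Y=\sum_{\iota\in I_1\sqcup\set{\epsilon}}x_\iota c_\iota=:g.
\]
Consider $g$ as a function of $(x_\iota)_{\iota\notin I_0}$ and of $(a,b)$, subject to the incidences in $I_0$.
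When these are fixed, the remaining $x_\iota$ parametrize all matrices $Y$ of trace $g$.
This identifies $\cN_0$ locally with $\cV_6(g)$.
By Lemmas~\ref{staudt}.\eqref{sc} and \ref{lagrange}, we can choose $(x^0_\iota)_{\iota\notin I_0}$ such that $g\approx f^{[N]}$.
We choose the other entries of $X^0$ such that $Y=0$.
\end{proof}

\begin{prp}[Normal form of a linear form in the inverse]\label{second}
There is an invertible $\cP_0\times\cL_0$ matrix $C$ such that
\[
\Phi(M):=\sum_{i\in\cP_0,\,j\in\cL_0}C_{i,j}\,(M^{-1})_{i,j}
\]
is equivalent to $f^{[N+8]}$ at some invertible $M\in\cM$.
\end{prp}

\begin{proof}
We work on $\cN$ where $A'$ is invertible, and replace the coordinate $B'$ by $B'':=B'-Y^tA'^{-1}Y$.
If $B''$ is invertible, then so is $S$, and $(S^{-1})_{1,2}=-A'^{-1}YB''^{-1}$.
By Lemma~\ref{schur},
\[
-\Phi=\tr(HY)=\sum_{(i,j)\in I}x_{i,j}\,(Ha_i)^tb_j,\qquad H:=B''^{-1}\,\bar b^tC^t\bar a\,A'^{-1}.
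\]
Let $\Theta=\diag(\theta_1,\theta_2,\theta_3)$ be invertible, with distinct $\theta_k^2$.
Take a base point with $A'=B''=1$, $a_i=\Theta^{-1}a_i^0$ and $b=b^0$, and define $C$ by requiring $H=\Theta$ there.
Varying $A'$ and $B''$ gives
\[
-\delta H_{k,l}=\theta_l\,\delta B''_{k,l}+\theta_k\,\delta A'_{k,l}.
\]
Since $\theta_k^2\ne\theta_l^2$ for $k\ne l$, every $\delta H$ occurs.
So the morphism to the space of tuples $((Ha_i)_i,b,X)$ is smooth.
The function $-\Phi$ is the pullback of $\sum_{\iota\in I}x_\iota c_\iota$.
For a suitable $X^0$, Lemmas~\ref{staudt}.\eqref{sc} and \ref{lagrange} give the claim.
\end{proof}

\section{Primitive graphs}\label{graphs}

In this section, we realize every point of $\cM$ by one primitive $\phi^4$ graph, and prove the Main Theorem.

\begin{dfn}[Primitive graphs]\label{prim}
An edge cut of a graph is \emph{proper} if each of its sides has at least two vertices.
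A \emph{primitive $\phi^4$ graph} is obtained by deleting one vertex from a $4$-regular graph all of whose proper cuts have at least six edges (see \cite[\S2]{Sch10}).
\end{dfn}

\subsection{Networks}

A \emph{network} is a graph with a set $T$ of \emph{terminal} vertices.
The other vertices are \emph{interior}.
For edge weights at which the interior block of the Laplacian is invertible, its Schur complement is the \emph{response matrix} (see \cite{CIM98}).
It lies in the space $\Lap(T)$ of symmetric $T\times T$ matrices with zero row sums.

We call a network \emph{full} if its vertices can be partitioned into connected sets, each containing exactly one terminal, any two of which are joined by at least two edges.

\begin{lem}[Responses of full networks]\label{response}
For a full network, every $\Lambda\in\Lap(T)$ is the response matrix at a point of the torus at which the response map is smooth.
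\end{lem}

\begin{proof}
Let $F$ be the union of spanning trees of the connected sets.
Describe a function on the vertices by its values $v$ on $T$ and its differences $w$ along the edges in $F$.
Its differences along the other edges are $Jv+Kw$, for constant matrices $J$ and $K$.
Set $\rho:=\diag(x_e^{-1})_{e\in F}$ and $D:=\diag(x_e)_{e\notin F}$.
The interior block becomes $\rho^{-1}+K^tDK$, and the response matrix is
\[
J^t\bigl(D-DK(1+\rho K^tDK)^{-1}\rho K^tD\bigr)J.
\]
As a function of $(\rho,D)$, this is regular along $\rho=0$.
There it equals $J^tDJ$, the Laplacian of the graph obtained by contracting $F$.
By fullness, $D\mapsto J^tDJ$ is onto $\Lap(T)$, and $\Lambda$ has a preimage $D^0$ with nonzero diagonal entries.
The morphism that records both $\rho$ and the response matrix is thus smooth, and hence open, near $(0,D^0)$.
So it attains a value $(\rho,\Lambda)$ with $\rho$ invertible at a point where it is smooth and $D$ is invertible.
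\end{proof}

\begin{lem}[Building blocks]\label{block}
For every even $n\ge4$, there is a graph $H_n$ with $n$ \emph{marked} vertices of degree $3$ and all other vertices of degree $4$, such that:
\begin{enumerate}[(a)]
\item\label{ba} Its vertices are partitioned into cycles $Z_0,\dots,Z_n$, any two of which are joined by at least five edges.
Each of $Z_1,\dots,Z_n$ contains one marked vertex.
\item\label{bb} Every proper cut has at least five edges.
\end{enumerate}
\end{lem}

\begin{proof}
For $l=1,\dots,n/2$, choose a word in the letters $0,\dots,n$ that begins with $2l-1$ and ends with $2l$.
Require that adjacent letters differ, and that any two distinct letters are adjacent at least five times.
The vertices of $H_n$ are the positions in these words.
Join consecutive positions, and join all occurrences of the letter $i$ into a cycle $Z_i$.
Mark the ends of the words.
This gives \eqref{ba}.

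Consider a proper cut with at most four edges.
It splits at most two of the cycles.
By \eqref{ba}, all unsplit cycles lie on one side.
Let $\Sigma$ be the other side.
A word meeting $\Sigma$ also meets an unsplit cycle, and so contains a cut edge.
Hence only one cycle is split, and all word edges at vertices of $\Sigma$ are cut.
Since $\Sigma$ has at least two vertices, at most one of them marked, the cut has at least $2+3$ edges.
This is a contradiction.
\end{proof}

\subsection{Gluing}

Let $T:=\cP\sqcup\cL\sqcup\set{o}$.
We call the following subsets of $T$ \emph{cliques}:
\[
T_\cP:=\cP\cup\set{o},\quad T_\cL:=\cL\cup\set{o},\quad T_i:=\set{i}\cup\set{j\mid(i,j)\in I},\quad i\in\cP.
\]
We distribute four half-edges at each element of $T$ among the cliques containing it.
A line gives one to each $T_i$ containing it, and the rest to $T_\cL$.
A point $i$ gives one or two to $T_i$, so that $T_i$ receives an even number, and the rest to $T_\cP$.
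The element $o$ gives one or two to $T_\cP$, so that $T_\cP$ receives an even number, and the rest to $T_\cL$.
Then $T_\cL$ receives an even number as well.
By Lemma~\ref{staudt}.\eqref{sa}, each clique receives at least one half-edge from each of its elements.

For a clique receiving $n$ half-edges, take a copy of $H_n$ and attach the half-edges to its $n$ marked vertices.
This defines a $4$-regular graph $\hat G$.
Let $G$ be obtained from it by deleting one vertex of the cycle $Z_0$ in one block.

\begin{lem}[Primitivity]\label{isprim}
The graph $G$ is a primitive $\phi^4$ graph.
\end{lem}

\begin{proof}
Cuts in $\hat G$ have even size, so we must exclude a proper cut with at most four edges.
By Lemma~\ref{block}.\eqref{bb}, each block would lie on one side of it, except possibly for one \emph{stray} vertex.
A stray vertex accounts for at least three cut edges within its block, so there is at most one altogether.
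Assign to each clique the side of its block.

Suppose that all cliques have the same side.
The other side $\Sigma$ then consists of elements of $T$ and at most one stray vertex.
It spans at most one edge, and the cut has at least $4\abs{\Sigma}-2\ge6$ edges.

Otherwise, at least five elements of $T$ belong to cliques of both sides.
Indeed, if $T_\cP$ and $T_\cL$ have the same side, then some $T_i$ has the other, and we take $i$ and four private lines through it.
If they have different sides, then for each point $i$ we take either $i$ or a private line through it.
Each of these elements is the middle of a path of length two between blocks of different sides.
The paths are disjoint, and each contains a cut edge unless it ends at the stray vertex.
So the cut has at least five edges.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Each block of $G$, together with its clique as the set of terminals, is a full network.
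To see this, join each terminal with the cycles attached to it, and add $Z_0$, or what is left of it, to any one of these sets.

Let $Q_G$ be the Laplacian of $G$ with the row and column of $o$ deleted.
Its Schur complement $M(x)$ onto $\cP\sqcup\cL$ is the sum of the response matrices, again with $o$ deleted.
This summation is a linear map
\[
\Lap(T_\cP)\oplus\Lap(T_\cL)\oplus\bigoplus_{i\in\cP}\Lap(T_i)\to\cM.
\]
It is onto, because the last summands give any $X$ supported on $I$, and the first two then give any $A$ and $B$.
By Lemma~\ref{response}, every point of $\cM$ is $M(x)$ for some $x\in\TT^E$ at which $x\mapsto M(x)$ is smooth.

By the all minors matrix-tree theorem (see \cite{Cha82}),
\[
\psi_G=\det Q_G,\qquad\psi_G(p)=\psi_G\cdot\sum_{v,w\ne o}\langle p_v,p_w\rangle\,(Q_G^{-1})_{v,w}.
\]
Near $x$, the polynomial $\psi_G$ is thus a unit times $\det M(x)$, and Proposition~\ref{first} proves (a).

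For (b), let the $p_v$ with $v\in\cP_0\sqcup\cL_0$ have Gram matrix $\left(\begin{smallmatrix}0&C\\C^t&0\end{smallmatrix}\right)$.
Let $p_o$ be minus their sum, and let all other momenta vanish.
Since $M(x)^{-1}$ is a block of $Q_G^{-1}$, we obtain $\psi_G(p)=2\psi_G\cdot\Phi(M(x))$.
Now apply Proposition~\ref{second}.

Inversion on $\TT^E$ gives the statements for the Symanzik polynomials.
\end{proof}

\section{Monodromy and resolution}

In this section, we recover invariants of $f$ from the normal forms.
Until \S\ref{ssres}, we take $\KK=\CC$.

\subsection{Zeta functions}

Let $g\ne0$ be a germ at $v^0$, and let $\pi$ be a log resolution of $g$.
Denote by $N_i$ the order of $g$, and by $\nu_i$ the log discrepancy, along the components $E_i$ of its normal crossing divisor.
With $E_J^\circ$ the open strata, the \emph{local topological zeta function} is
\[
Z_g(s):=\sum_J\chi(E_J^\circ\cap\pi^{-1}(v^0))\prod_{i\in J}\frac1{\nu_i+N_is}.
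\]
Let $b_g$ be the local Bernstein--Sato polynomial.
Let $\Eig(g)$ be the set of monodromy eigenvalues that occur on Milnor fibers at zeros of $g$ arbitrarily close to $v^0$.
All three are invariant under $\approx$.

For each pole $\sigma$ of $Z_g$, the \emph{monodromy conjecture} asserts that $e^{2\pi i\sigma}\in\Eig(g)$, and the \emph{strong monodromy conjecture} that $b_g(\sigma)=0$.
We use the following known results.
\begin{compactitem}
\item The set $\Eig(g)$ consists of the numbers $e^{2\pi i\sigma}$ with $b_g(\sigma)=0$ (see \cite{Kas83,Mal83}).
\item The germs $g$ and $g^{[1]}$ have the same monodromy eigenvalues at their base points, and $\Eig(g)=\Eig(g^{[1]})$ (see \cite{Mas01}).
\item The roots of $b_{g^{[1]}}(s)/(s+1)$ are those of $b_g(s)/(s+1)$ shifted by $-1$ (see \cite[Thm.~0.8]{Sai94}).
\end{compactitem}

We compute $Z_g$ through the motivic integral $\hat Z_g(s):=\int\LL^{-s\ord g}$ over the arcs centered at $v^0$, using Fubini's theorem (see \cite{CL08}).
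Write $\cO:=\CC[[t]]$, and normalize the measure so that $t\cO$ has volume $1$.
Then $\hat Z_g$ is given by the same sum as $Z_g$, with classes of varieties in place of $\chi$ and with factors $(\LL-1)/(\LL^{\nu_i+N_is}-1)$.
It specializes to $Z_g$ under the Euler characteristic, where $\LL\to1$ (see \cite[\S2]{DL98}).

\begin{lem}[Poles under stabilization]\label{susp}
If $\sigma\ne-1$ is a pole of $Z_g$, then $\sigma-N$ is a pole of $Z_{g^{[N]}}$.
\end{lem}

\begin{proof}
This is a case of the Thom--Sebastiani principle.
Set $w:=\LL^{-s-1}$ and $\kappa:=(\LL-1)w/(1-w)$, which is the integral of $\LL^{-s\ord z}$ over $t\cO$.
Fix an arc with $\ord g=j$, and let $\ord y=i$.
If $i<j$, then $g+yz$ is uniformly distributed in $t^{i+1}\cO$.
Otherwise it has order $j$.
The integral over $y,z\in t\cO$ is therefore
\[
\kappa(\LL-1)\sum_{i=1}^{j-1}w^i+\LL w^j=\kappa^2+(\LL-\kappa^2w^{-1})w^j.
\]
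Integrating over the arc and specializing gives
\[
(s+1)^2Z_{g^{[1]}}(s)=1+s(s+2)Z_g(s+1).
\]
In terms of $R_g(s):=((s+1)Z_g(s)-1)/s$, this reads $R_{g^{[1]}}(s)=R_g(s+1)$.
Since $\sigma<0$, the claim follows.
\end{proof}

Both of the next two lemmas involve the variety
\[
F:=\set{S\in\Sym_6\mid\lambda(S)=1,\ \det S\ne0}.
\]
The torus of matrices $\diag(d,d^{-1})$, with $d$ diagonal of size $3$, acts on it by congruence.
Its fixed points have $A=B=0$ and $Y$ diagonal.
They form the complement of three general lines in $\CC^2$, and hence
\begin{equation}\label{chi}
\chi(F)=1.
\end{equation}

\begin{lem}[Zeta function of the model]\label{zeta}
There are $\alpha,\beta\in\QQ(s)$, independent of $g$, such that $\beta\ne0$ and
\[
Z_{D_6(g)}(s)=\alpha(s)+\beta(s)\,Z_g(6s+20).
\]
\end{lem}

\begin{proof}
Take a $\GL_6$-equivariant log resolution of the determinantal divisor in $\PP(\Sym_6)$, and pull it back to $\Sym_6\setminus\set{0}$.
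By Lemma~\ref{trans}, all its strata are smooth over the affine line via $\lambda$.
For $\tau\in\cO$, its fiber over $\tau$ is thus a log resolution with relative normal crossings over $\cO$ and the same numerical data.
So the integral of $\LL^{-s\ord\det S}$ over
\[
\set{S\in\Sym_6(\cO)\mid S\not\equiv0\bmod t,\ \lambda(S)=\tau}
\]
is the usual sum over the strata of the fiber over $\tau(0)$.
Denote it by $J_{\tau(0)}(s)$.

Now fix an arc in $\cV$ with $\ord g=j$, and integrate over all $S\equiv0\bmod t$ with $\lambda(S)=g$.
The order $i$ of $S$ satisfies $1\le i\le j$.
Substitute $S=t^iS'$ if $i<j$, and $S=gS'$ if $i=j$.
As $\dim\ker\lambda=20$, this gives
\[
J_0\sum_{i=1}^{j-1}w^i+J_1w^j=\frac{J_0w}{1-w}+\Bigl(J_1-\frac{J_0}{1-w}\Bigr)w^j,\qquad w:=\LL^{-6s-20}.
\]
Integrating over the arc turns $w^j$ into $\hat Z_g(6s+20)$.

The strata in $J_0$ are $\CC^*$-bundles over their projectivizations, so $J_0$ has a factor $\LL-1$.
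Hence $J_0/(1-w)$ specializes to a rational function $\alpha$, and $\alpha$ vanishes at $s=\infty$ due to the factor $1/(6s+20)$.
The specialization of $J_1$ has the value $\chi(F)$ at $s=\infty$.
The claimed formula follows, with $\beta(\infty)=1$ by \eqref{chi}.
\end{proof}

\subsection{Monodromy}

\begin{lem}[Eigenvalues of the model]\label{eig}
Let $\zeta$ be a root of unity with $\zeta^6\ne1$.
Then $\zeta\in\Eig(D_6(g))$ if and only if $\zeta^6\in\Eig(g)$.
\end{lem}

\begin{proof}
Let $\cK_\zeta$ be the rank one local system on $\CC^*$ with monodromy $\zeta$.
For a function $\varphi$, let $j$ denote the inclusion of $\set{\varphi\ne0}$.
By the Wang sequence, $\zeta$ is a monodromy eigenvalue at a zero of $\varphi$ if and only if $Rj_*\varphi^*\cK_\zeta$ has a nonzero stalk there.
Signs do not matter, since the eigenvalues are stable under inversion.

Compactify $\cV_6(g)$ over $\cV$ as
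\[
\bar\cV:=\set{((S:w),v)\in\PP(\Sym_6\oplus\CC)\times\cV\mid\lambda(S)=w\,g(v)},
\]
with projection $\pi$ to $\cV$.
Let $j$ be the inclusion of $U:=\set{w\det S\ne0}$, and let $\cF$ be the pullback of $\cK_\zeta$ to $U$ along $w^{-6}\det S$.

We claim that the cone of $j_!\cF\to Rj_*\cF$ is supported on $\set{S=0}$.
Pass to the affine cone over $\bar\cV$.
Where $S\ne0$, it is transversal to the $\GL_6$-orbits in $\Sym_6\times\CC\times\cV$ by Lemma~\ref{trans}.
By smooth base change, it suffices to consider $w^{-6}\det S$ on $\Sym_6\times\CC$.
A point with $w=0$ is fixed by the circle action scaling $w$, under which this function has weight $-6$.
A point with $\det S=0$ is fixed by the circle action scaling a vector in the kernel of $S$, under which it has weight $2$.
In both cases, the local system has nontrivial monodromy along the orbits, so its cohomology in a small invariant ball vanishes.
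This proves the claim.

Over a zero of $g$, the fiber of $U$ carries the scaling action of $\CC^*$, along which $\cF$ has monodromy $\zeta^6\ne1$.
So its compactly supported cohomology vanishes.
Over $\set{g\ne0}$, dividing $S$ by $wg$ identifies $U$ with $F\times\set{g\ne0}$, and $\cF$ with $\cF_F\boxtimes g^*\cK_{\zeta^6}$ for a rank one local system $\cF_F$ on $F$.
With $j'$ the inclusion of $\set{g\ne0}$, we obtain
\begin{align*}
R\pi_*j_!\cF&\cong R\Gamma_c(F,\cF_F)\otimes j'_!\,g^*\cK_{\zeta^6},\\
R\pi_*Rj_*\cF&\cong R\Gamma(F,\cF_F)\otimes Rj'_*\,g^*\cK_{\zeta^6}.
\end{align*}
The second line is the Verdier dual of the first one for $\zeta^{-1}$.

The proper map $\pi$ takes $\set{S=0}$ isomorphically onto $\set{g=0}$.
At a zero $v$ of $g$, the first complex has zero stalk.
By the claim, it follows that
\[
(Rj_*\cF)_{(0,v)}\cong R\Gamma(F,\cF_F)\otimes(Rj'_*\,g^*\cK_{\zeta^6})_v.
\]
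The first factor is nonzero by \eqref{chi}.
At all other zeros of $D_6(g)$, the stalk of $Rj_*\cF$ vanishes by the claim.
\end{proof}

\begin{thm}[Reduction of the monodromy conjectures]\label{mc}\
\begin{enumerate}[(a)]
\item The monodromy conjecture holds for all complex polynomials if and only if it holds for $\psi_G$ at the points of multiplicity $6$ in $\TT^E$, for all primitive $\phi^4$ graphs $G$.
\item The strong monodromy conjecture holds for all complex polynomials if and only if it holds for $\psi_G(p)$ on $\TT^E\setminus X_G$, for all primitive $\phi^4$ graphs $G$ and all momenta $p$ supported on seven vertices.
\end{enumerate}
\end{thm}

\begin{proof}
Only the sufficiency needs a proof.
Let $f$ be a complex polynomial, considered at the origin.
Spread out a log resolution and a functional equation for $b_f$ over a finitely generated $\QQ$-algebra.
Specializing at a general closed point preserves $Z_f$ and replaces $b_f$ by one of its divisors.
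A counterexample to either conjecture thus stays a counterexample, and we may assume that $f$ has algebraic coefficients.
By Remark~\ref{alg} and the Main Theorem, for all large $N$, the germ $D_6(f^{[N]})$ is equivalent to a germ as in (a), and $f^{[N]}$ to a germ as in (b).
Let $\sigma$ be a pole of $Z_f$.

\begin{asparaenum}[(a)]
\item Since $1\in\Eig(f)$, we may assume that $\sigma\notin\ZZ$.
Choose $N$ so large that $s_0:=(\sigma-N-20)/6$ is neither a pole of $\alpha$ nor a zero of $\beta$.
By Lemmas~\ref{susp} and \ref{zeta}, $s_0$ is a pole of the zeta function of $D_6(f^{[N]})$.
By hypothesis, $\zeta:=e^{2\pi is_0}\in\Eig(D_6(f^{[N]}))$.
As $\zeta^6=e^{2\pi i\sigma}\ne1$, Lemma~\ref{eig} gives $e^{2\pi i\sigma}\in\Eig(f^{[N]})=\Eig(f)$.

\item Since $b_f(-1)=0$, we may assume that $\sigma\ne-1$.
By Lemma~\ref{susp} and the hypothesis, $\sigma-N$ is a root of $b_{f^{[N]}}$.
It differs from $-1$, so $\sigma$ is a root of $b_f$.\qedhere
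\end{asparaenum}
\end{proof}

\subsection{Embedded resolution}\label{ssres}

A \emph{log resolution} of a divisor $D$ on a smooth variety $\cV$ is a proper birational morphism from a smooth variety, which is an isomorphism outside $D$, and under which the preimage of $D$ has simple normal crossing support.
Consider the class of pairs $(\cV,D)$ all of whose germs along $D$ are equivalent to germs of Kirchhoff polynomials.
By a \emph{functorial log resolution of graph hypersurfaces} we mean a choice of a log resolution for each pair in this class that commutes with pullback along smooth morphisms.

\begin{thm}[Reduction of resolution]\label{res}
Suppose that $\ch\KK\ne3$, and that graph hypersurfaces over $\KK$ have a functorial log resolution.
Then every nonzero $f\in\KK[u_1,\dots,u_m]$ whose coefficients are algebraic over the prime field has a log resolution.
\end{thm}

\begin{proof}
Set $g:=f^{[N]}$ with $N$ large.
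The divisor of $D_6(g)$ on all of $\cV_6(g)$ belongs to the above class.
Indeed, the Main Theorem and Remark~\ref{alg} cover its points with $S=0$ and $y=z=0$.
At any other point, either $g$ is smooth or Lemma~\ref{trans} applies.
The germ is then equivalent to one of the generic determinant on $\Sym_6$, which is the Kirchhoff polynomial of the complete graph $K_7$.

Let $\Gamma$ be the group generated by the congruences with the matrices $\diag(d,d^{-1})$ for diagonal $d$, by the simultaneous cyclic permutation of the three indices in $A,B,Y$, and by $(y,z)\mapsto(ty,t^{-1}z)$.
It is an extension of $\ZZ/3$ by a torus, and hence linearly reductive.
Its fixed locus in $\cV_6(g)$ is given by $A=B=0$, $y=z=0$ and $Y=\frac13f(u)\cdot1$.
This is a copy of $\KK^m$, on which $D_6(g)$ equals $-(f/3)^6$.

By functoriality, the action lifts to the log resolution (see \cite[Prop.~3.9.1]{Kol07}).
Its fixed locus there is smooth (see \cite[Prop.~1.3]{Ive72}).
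One component $\cV'$ maps properly and birationally onto $\KK^m$, and isomorphically over $\set{f\ne0}$.
It remains to check that the normal crossing divisor restricts to one on $\cV'$.

At a point of $\cV'$, the group $\Gamma$ permutes the components of the divisor.
By linear reductivity, each of them has a formal equation that is semi-invariant under its stabilizer.
This equation is invariant, since otherwise it would vanish on $\cV'$.
So we can choose equations that are permuted by $\Gamma$.
Those in one orbit agree on $\cV'$.
The orbit sums of their differentials are independent invariant covectors, and hence stay independent on the tangent space of $\cV'$.
\end{proof}

\section{Configurations of small corank}

In this section, we find the smallest multiplicity at which configuration hypersurfaces are universal.
We take $\KK=\CC$ and allow holomorphic maps in Definition~\ref{germ}.

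A configuration is given by linear forms $\ell_e$, $e\in E$, that span the dual of a vector space $W$ of dimension $r$.
We write
\[
Q_x(w,w'):=\sum_{e\in E}x_e\,\ell_e(w)\ell_e(w'),\qquad\psi_W:=\det Q_x.
\]
Fix a point $x^0$, let $U:=\ker Q_{x^0}$, and choose a complement $W'$ of $U$.
The multiplicity of $\psi_W$ at $x^0$ is $\dim U$ (see \cite{Pat10}).
Near $x^0$, the function $\psi_W$ is a unit times $\det q$, where $q$ is the Schur complement of $Q_x\vert_{W'}$.
It satisfies
\begin{equation}\label{dq}
q(x^0)=0,\qquad dq(x^0)=\sum_{e\in E}(\ell_e\vert_U)^2\,dx_e.
\end{equation}

\subsection{Corank two}

\begin{prp}[Monodromy at double points]\label{two}
At a point of multiplicity at most $2$, all monodromy eigenvalues of $\psi_W$ are $\pm1$.
\end{prp}

\begin{proof}
We may assume that $\dim U=2$.
If three of the $\ell_e\vert_U$ are pairwise independent, then $q$ is a submersion by \eqref{dq}, and the germ is that of a quadratic form of rank $3$.
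Otherwise, $U$ has a basis $w_1,w_2$ with disjoint supports $E_1,E_2\subseteq E$.
Pick $e_i\in E_i$, and take $W':=\ker\ell_{e_1}\cap\ker\ell_{e_2}$.
Then $x_{e_i}$ occurs only in $q_{i,i}$, with a nonzero constant coefficient.
Thus $\psi_W\approx(g^2)^{[1]}$ where $g:=q_{1,2}$.
We may assume that $g\ne0$, and it suffices to show that its only monodromy eigenvalue is $1$.

For $\alpha,\beta\in W'$ near $0$, set $L:=Q_x(w_1+\alpha,w_2+\beta)$.
Translating $\alpha$ and $\beta$ by functions of $x$ turns $L$ into $g+Q_x(\alpha,\beta)$, so $L\approx g^{[r-2]}$.
On the other hand, replace $x_e$ by the coordinate
\[
\xi_e:=\begin{cases}(x_e-x_e^0)\ell_e(w_1)+x_e\ell_e(\alpha)&\text{if }e\in E_1,\\(x_e-x_e^0)\ell_e(w_2)+x_e\ell_e(\beta)&\text{if }e\in E_2.\end{cases}
\]
Since $w_1,w_2\in\ker Q_{x^0}$, we find
\[
L=\sum_{e\in E_1}\xi_e\ell_e(\beta)+\sum_{e\in E_2}\xi_e\ell_e(\alpha)+\sum_{e\notin E_1\cup E_2}x_e\ell_e(\alpha)\ell_e(\beta).
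\]
Scaling $\beta$ and $(\xi_e)_{e\in E_2}$ fixes the base point, and $L$ has weight one under this action.
So the monodromy of $L$ is trivial.
\end{proof}

\subsection{Corank three}

Let $V$ be a $3$-dimensional space with a nondegenerate quadratic form $\abs{-}^2$.
Using an orthonormal basis, we identify linear maps $p\colon W^\vee\to V$ with triples in $W^3$.
Set
\[
c_e(p):=\abs{p(\ell_e)}^2,\qquad L(x,p):=\sum_{e\in E}x_ec_e(p)=\sum_{i=1}^3Q_x(p_i,p_i).
\]

\begin{lem}[Normal form at corank three]\label{net}
Suppose that $p^0\in W^3$ is a basis of $U$, that $c_e(p^0)=0$ for all $e\in E$, and that five of the vectors $p^0(\ell_e)$ are pairwise independent.
Then $\psi_W\approx D_3(g)$ for a germ $g$ with the following property.
In suitable coordinates at $(x^0,p^0)$, the function $L$ is the sum of $\rho g$ and a nondegenerate quadratic form in $3(r-3)+10$ further variables.
Here $\rho$ is a nonvanishing coordinate that does not occur in $g$.
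\end{lem}

\begin{proof}
Write $q$ in the basis $p^0$.
By \eqref{dq} and the hypothesis, the image of $dq(x^0)$ is the space of traceless matrices in $\Sym_3$.
So the traceless part $T$ of $q$ extends to local coordinates $(T,v)$, and
\[
\tr q=g(v)+\tr(\mu T)
\]
for a traceless symmetric matrix $\mu=\mu(T,v)$ that vanishes at $x^0$.
Set $h:=(1-\mu)^{1/2}$ and $S:=hqh$.
Then $\tr S=\tr((1-\mu)q)=g(v)$, and $S$ agrees with $q$ to first order.
So $x\mapsto(S,v)$ is a local isomorphism onto $\cV_3(g)$, and $\psi_W\approx D_3(g)$.

Describe the component of $p$ in $U^3$ by a $3\times3$ matrix $k$ near $1$.
Completing squares writes $L$ as $\tr(kk^tq)$ plus a nondegenerate form in $3(r-3)$ further variables, whose coefficients can be made constant.
The map $k\mapsto kk^t$ is a submersion.
Write $kk^t=\rho(1-\mu+T')$ with $T'$ traceless.
Then $\tr(kk^tq)=\rho g+\tr(\rho T'\cdot T)$, and the last term has rank $10$.
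\end{proof}

\begin{thm}[Universality at triple points]\label{three}
Let $f\in\CC[u_1,\dots,u_m]$, considered at a singular point of $\set{f=0}$.
Then some configuration polynomial has a germ equivalent to $D_3(f^{[N]})$, for some $N\ge0$.
\end{thm}

\begin{proof}
We first evaluate $f$ using variables $t_1,\dots,t_d$ with nonzero base values.
The first $m$ of them are translates of $u_1,\dots,u_m$.
Each later one is determined from earlier ones by an equation that is affine linear either in the $t_i$ or in the $t_i^{-1}$.
Squares can be formed in this way, because
\[
\frac1t-\frac1{t+1}=\frac1{t^2+t},
\]
and products are linear combinations of squares.
Adding general constants keeps all base values nonzero.
So we can arrange that $f(u)$ is an affine linear function of $t$.
Finally, for each variable $t_i$ used so far, add a twin $t_{i'}$ with the equation $t_{i'}=2t_i$.
Then $d\ge2m$ is even, and there are $d-m$ equations.

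Take coordinates on $V$ with $\abs{(v_+,v_0,v_-)}^2=v_+v_--v_0^2$.
Let $W^\vee:=V\oplus\CC^d$, with basis $\omega_1,\dots,\omega_d$ of the second summand, and let $W'$ be the annihilator of $V$.
Define $p_t\colon W^\vee\to V$ by $p_t\vert_V=\mathrm{id}$ and $p_t(\omega_i)=(t_i,0,t_i^{-1})$, and let $p^0$ be its base value.
Note that
\begin{equation}\label{prod}
\Bigl\vert p_t\Bigl(\sum_i\gamma_i\omega_i+(\gamma_+,0,\gamma_-)\Bigr)\Bigr\vert^2=\Bigl(\sum_i\gamma_it_i+\gamma_+\Bigr)\Bigl(\sum_i\gamma_it_i^{-1}+\gamma_-\Bigr).
\end{equation}
Our configuration consists of the following elements of $W^\vee$:
\begin{compactenum}[(1)]
\item five pairwise independent isotropic vectors in $V$;
\item the elements $\omega_i\pm(0,1,0)$;
\item for each equation, an element for which one factor in \eqref{prod} is that equation and the other is a unit;
\item an element for which one factor is the linear function giving $f$ and the other is a unit;
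\item for each pair of twins, the elements $\omega-p^0(\omega)$ for $\omega=\omega_{i'}-2\omega_i$ and $\omega=2\omega_{i'}-\omega_i$.
\end{compactenum}

The equations $c_e=0$ of type (1) say that $p\vert_V$ is a similitude.
After composing $p$ with its inverse, those of type (2) say that $p=p_t$ for some $t$.
Those of type (3) then determine $t$ from $u$.
At each stage the differentials are independent.
So these $N':=5+3d-m$ equations define a smooth germ $R$ that is smooth over $u$.
On $R$, the $c_e$ of type (4) is a unit times $f(u)$.
Those of type (5) vanish on $R$ by \eqref{prod}, and have zero differential at $p^0$.

By Lemma~\ref{lagrange}, $L=\eta f+\sum_{i=1}^{N'}y_iz_i$ at a point $(x^0,p^0)$, where the weights of type (5) can be varied without changing the others.
As $f$ is singular, this is a critical point of $L$.
So the three components of $p^0$ lie in $\ker Q_{x^0}$, and they span a complement of $W'$.
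The elements of type (5) restrict to a basis of the dual of $W'$.
For general weights of that type, $Q_{x^0}\vert_{W'}$ is therefore nondegenerate, and $p^0$ is a basis of $U$.

Lemma~\ref{net} now gives $\psi_W\approx D_3(g)$, and writes $L$ as $\rho g$ plus a form of rank $3d+10$.
Set $N:=3d/2-m$, so that $2N'=2N+3d+10$.
The residual part in the splitting lemma is unique up to a change of coordinates, also for non-isolated singularities (see \cite[\S2]{GP25}).
So we may cancel the forms of rank $3d+10$ in the two expressions for $L$.
This gives $g\approx f^{[N]}$.
\end{proof}

\section{Examples}

In this section, we specialize the polynomial $f$, with $\KK=\CC$.

\begin{exa}[Roots of unity]
For $f=u^d$, the set $\Eig(f^{[N]})$ consists of all $d$th roots of unity.
By Lemma~\ref{eig} and its proof, every root of unity $\zeta$ with $\zeta^6\ne1$ is therefore a monodromy eigenvalue at a point of multiplicity six of a primitive $\phi^4$ graph hypersurface.
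The corresponding pole of the zeta function is $-(N+20+1/d)/6$ for $d\ge2$ and $N$ large.
Compare this with Proposition~\ref{two}.
\end{exa}

\begin{exa}[Singularities of degeneracy loci]
Let $f_1,\dots,f_c\in\ZZ[u]$, and take $f:=\sum_{i\le j}v_{i,j}f_if_j$ with new variables $v_{i,j}$.
The points of multiplicity $k$ of $D_k(f^{[N]})$ form the hypersurface $\set{f^{[N]}=0}$.
Its singular locus is the product of the variety $\set{f_1=\dots=f_c=0}$ with an affine space.
Up to smooth factors, every singularity of a reduced variety over $\QQ$ thus occurs on the singular locus of the sixth degeneracy locus of a primitive $\phi^4$ graph.
It also occurs on the singular locus of the third degeneracy locus of a configuration.
\end{exa}

\end{document}
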